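# ON THE RELATIONS BETWEEN SPECIAL CYCLES ON AN ORTHOGONAL MODULAR VARIETY

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the modular variety of an even lattice of signature $(n,2)$ that contains $r$ hyperbolic planes at every prime. We prove that for $3r<n$ rational and homological equivalence coincide on the special cycles of codimension $r$, and that their span in the Chow group is dual to an explicit space of Siegel modular forms. In particular, Kudla's modularity accounts for all relations between these cycles, and the Kudla–Millson lift of genus $r$ is injective.

We also show that for infinitely many unimodular lattices the lift has a kernel when $3r=n+4$. Special cycles then satisfy a relation in cohomology that does not follow from modularity.

As an application, we determine the Noether–Lefschetz part of the Chow groups of the moduli spaces of K3 surfaces in codimension at most $6$.

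**Contents**

Introduction
1. Some inputs on Siegel modular forms
2. A sum over sublattices
3. Preliminaries on special cycles
4. Duality and the Lefschetz decomposition
5. Examples beyond the range
6. Application: The moduli space of K3 surfaces

## Introduction

**0.1.** Let $L$ be an even lattice of signature $(n,2)$, and let $X$ be its modular variety. Borcherds proved in [4] that the special divisors on $X$ are the coefficients of a modular form of weight $1+n/2$. For the special cycles $C(T,\mu)$ of codimension $r$, the analogous statement was proved in cohomology by Kudla and Millson [17]. In the Chow group it was conjectured by Kudla and proved by Zhang [25] and Bruinier–Raum [7].

Modularity gives many linear relations between special cycles, and two questions remain. Does it give all of them? And is a homologically trivial combination of special cycles rationally trivial?

Both questions are tied to the injectivity problem for the Kudla–Millson lift. For divisors, Bruinier [5] proved injectivity when $L$ splits two hyperbolic planes; this underlies his converse theorem for Borcherds products. See also [6]. Genus $2$ was treated, under splitting hypotheses on $L$, by Kiefer and Zuffetti [13]. Our first result answers both questions in arbitrary codimension $r<n/3$.

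We consider the following condition.

$(\mathrm H_r)$ *For every prime $p$, the lattice $L\otimes\mathbb Z_p$ contains an orthogonal sum of $r$ hyperbolic planes.*

It holds, for instance, if $L^\vee/L$ is generated by at most $n+1-2r$ elements.

Let $\mathrm{SC}^r(X)\subset \mathrm{CH}^r(X)$ be the span of the classes $C(T,\mu)$. Let $\mathcal S_r$ be the space of Siegel cusp forms of genus $r$ and weight $1+n/2$ for the Weil representation of $L$, with $\mathcal S_0=\mathbb C$. In 1.3 we define a space of modular forms $\mathcal M_r\supset\mathcal S_r$ by a support condition on the singular Fourier coefficients.

*Theorem 1. — Assume $3r<n$ and $(\mathrm H_r)$. Then the cycle class map is injective on $\mathrm{SC}^r(X)$, and taking generating series gives an isomorphism*
$$\mathrm{Hom}_{\mathbb Q}\bigl(\mathrm{SC}^r(X),\mathbb C\bigr)\xrightarrow{\ \sim\ }\mathcal M_r .$$
*We have $\dim \mathrm{SC}^r(X)=\sum_{t=0}^r\dim\mathcal S_t$. The Kudla–Millson lift $\mathcal S_r\to H^{2r}(X,\mathbb C)$ is injective.*

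**0.2.** Let $\lambda$ be the Hodge class. Although $X$ is not compact, a class of codimension at most $n-2$ has a degree with respect to $\lambda$; see 3.4.

*Theorem 2. — Under the same assumptions, the pairing $(z,z')\mapsto\deg(zz')$ on $\mathrm{SC}^r(X)$ is non-degenerate. There is an orthogonal decomposition*
$$\mathrm{SC}^r(X)=\bigoplus_{t=0}^r\lambda^{r-t}P^t,$$
*where $P^t\subset \mathrm{SC}^t(X)$ is dual to $\mathcal S_t$. Multiplication by $\lambda^{n-2-2r}$ is injective on $\mathrm{SC}^r(X)$.*

In cohomology, Bruinier and Zuffetti [8] related the Lefschetz decomposition to the decomposition of modular forms into Eisenstein, Klingen and cuspidal parts. The intersection pairing on special cycles of compact Shimura varieties was studied by Kudla in [16].

**0.3.** The proofs use only the degrees of special cycles on special subvarieties. Their generating series are products of a theta series and an Eisenstein series, and we show that these products span $\mathcal M_r$.

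The Rankin convolution involved goes back to Andrianov and Kalinin [1]. The strategy is modelled on Böcherer's solution of the basis problem [3], and the use of hyperbolic planes to reach every Fourier coefficient follows Bruinier [5].

The trivial bound on Fourier coefficients would give the range $4r<n$. We reach $3r<n$ by means of Proposition 2.2, which combines a mean square bound with a count of rational isometries. Related estimates were obtained by representation theory in [9].

**0.4.** The fraction $1/3$ is not an artefact of the proof.

*Theorem 3. — Let $j\ge1$, let $L$ be even unimodular of signature $(24j+2,2)$, and let $r=8j+2$. Then the Kudla–Millson lift of genus $r$ is not injective. There are a cusp form $F=\sum a_F(T)q^T$ in $\mathcal S_r$ and a finite rational combination $\sum c_T\,C(T)$ that is homologically trivial and satisfies $\sum c_T\,a_F(T)\neq0$.*

For these lattices Theorem 1 covers all $r\le 8j$. So the first codimension in which modularity fails to give all cohomological relations is $8j+1$ or $8j+2$.

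We do not settle the second question of 0.1 for $3r\ge n$. In particular, we do not know whether the cycle in Theorem 3 vanishes in the Chow group.

**0.5.** In the final section we turn to the moduli space $\mathcal F_g$ of quasi-polarized K3 surfaces of genus $g$. Let $\mathrm{NL}^*(\mathcal F_g)$ be the subalgebra of its Chow ring generated by the Noether–Lefschetz loci of all codimensions. By Pandharipande and Yin [23], these loci generate the tautological ring.

*Theorem 4. — For all $g\ge2$ and $r\le6$, the cycle class map is injective on $\mathrm{NL}^r(\mathcal F_g)$. This space has dimension $\sum_{t=0}^r\dim\mathcal S_t$, where $\mathcal S_t$ is taken in weight $21/2$ for the Weil representation of $\langle 2g-2\rangle$.*

*Conventions.* — Varieties and stacks are over $\mathbb C$. Chow groups have $\mathbb Q$-coefficients. We write $Q(x)=(x,x)/2$. For a tuple $x=(x_1,\dots,x_r)$ we write $Q(x)$ for the matrix $\bigl((x_i,x_j)/2\bigr)$.

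## 1. Some inputs on Siegel modular forms

**1.1.** Let $L$ be an even lattice of signature $(n,2)$. Put $V=L\otimes\mathbb Q$, $A=L^\vee/L$ and $k=1+n/2$.

Let $\Gamma_r$ be the metaplectic cover of $\mathrm{Sp}_{2r}(\mathbb Z)$, and let $\Gamma_{r,\infty}$ be the inverse image of the Siegel parabolic subgroup. The group $\Gamma_r$ acts unitarily on $\mathbb C[A^r]=\bigoplus_\mu\mathbb C\,\mathfrak e_\mu$ through the Weil representation. We normalize this action so that translation by a symmetric integral matrix $B$ multiplies $\mathfrak e_\mu$ by $e^{2\pi i\,\mathrm{tr}(Q(\mu)B)}$.

A holomorphic modular form of weight $k$ for this representation has an expansion
$$F(\tau)=\sum_{\mu\in A^r}\ \sum_{T\ge0}a_F(T,\mu)\,q^T\mathfrak e_\mu,\qquad q^T=e^{2\pi i\,\mathrm{tr}(T\tau)},$$
in which $T\equiv Q(\mu)$ modulo half-integral matrices. Since $2k\equiv n-2\pmod 4$, we have
$$a_F({}^tgTg,\mu g)=a_F(T,\mu)\qquad\text{for all }g\in \mathrm{GL}_r(\mathbb Z).\tag{1.1.1}$$

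The form $F$ lies in the space $\mathcal S_r$ of cusp forms if and only if $a_F(T,\mu)=0$ for all singular $T$. Writing $\tau=\xi+iy$, the Petersson product
$$\langle F,F'\rangle=\int_{\Gamma_r\backslash\mathbb H_r}\bigl\langle F(\tau),F'(\tau)\bigr\rangle\det(y)^{k-r-1}\,d\xi\,dy$$
converges when one of the two forms is cuspidal.

**1.2.** A *marked lattice* is a free $\mathbb Z$-module $N$ of finite rank, with a positive definite quadratic form $Q\colon N\to\mathbb Q$ and a homomorphism $\mu\colon N\to A$ such that $Q(v)\equiv Q(\mu(v))\bmod\mathbb Z$ for all $v$.

A sublattice of a marked lattice is again marked. If $U\subset V$ is a positive definite subspace, then $N_U=U\cap L^\vee$ is a marked lattice.

A basis of a marked lattice $N$ of rank $r$ determines a pair $(T,\mu)$ with $T>0$. We put $\det N=\det T$. For $F\in\mathcal S_r$ we put
$$a_F(N)=a_F(T,\mu),\qquad b_F(N)=a_F(N)\,(\det N)^{-k/2}.$$
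By (1.1.1) these numbers do not depend on the basis.

**1.3.** Let $\mathcal M_r$ be the space of modular forms $F$ as in 1.1 such that $a_F(T,\mu)=0$ whenever there is a $v\in\mathbb Z^r$ with $Tv=0$ and $\mu v\ne0$. It is finite dimensional and contains $\mathcal S_r$. We put $\mathcal M_0=\mathbb C$.

The Siegel operator $\Phi\colon\mathcal M_r\to\mathcal M_{r-1}$ is given by
$$a_{\Phi F}(T,\mu)=a_F\bigl(T\oplus0,(\mu,0)\bigr).$$
Every singular $T$ is $\mathrm{GL}_r(\mathbb Z)$-equivalent to a matrix $T'\oplus0$. Hence the kernel of $\Phi$ on $\mathcal M_r$ is $\mathcal S_r$.

**1.4.** We shall use the classical formula
$$\int_{y>0}e^{-4\pi\,\mathrm{tr}(Ty)}\det(y)^{s-r-1}\,dy=c_r(s)\,(\det T)^{\frac{r+1}2-s},\tag{1.4.1}$$
valid for $T>0$ and real $s>r$, with $c_r(s)>0$.

**1.5.** *Lemma. — Assume $k>r$. If $F\in\mathcal S_r$ and $\epsilon>0$, then*
$$\sum_N|b_F(N)|^2(\det N)^{-\epsilon}<\infty,$$
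*where $N$ runs over the isomorphism classes of marked lattices of rank $r$.*

*Proof.* This is the Rankin–Selberg bound. Put $\sigma=\frac{r+1}2+\epsilon$. The Eisenstein series
$$\sum_{\gamma\in\Gamma_{r,\infty}\backslash\Gamma_r}(\det \mathrm{Im}\,\gamma\tau)^\sigma$$
converges and has moderate growth. Its integral against the invariant, rapidly decreasing function $\|F\|^2\det(y)^k$ is therefore finite.

Unfold this integral, apply Parseval's identity in $\xi$, and use (1.4.1). All terms are non-negative, and we obtain a positive multiple of
$$\sum_N|\mathrm{Aut}\,N|^{-1}\,|a_F(N)|^2(\det N)^{-k-\epsilon}.$$
Finally, the orders of the finite subgroups of $\mathrm{GL}_r(\mathbb Z)$ are bounded. $\square$

## 2. A sum over sublattices

In this section $r\ge1$ and $k>r$. All sublattices have finite index.

**2.1.** *Lemma. — Let $N$ be a lattice in a positive definite rational quadratic space $U$ of dimension $r$. For $g\in \mathrm O(U)$ put $H(g)=[N:N\cap g^{-1}N]$. Then $\sum_{g\in \mathrm O(U)}H(g)^{-s}$ converges for $s>r-1$.*

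*Proof.* For $r=1$ the group is finite, so assume $r\ge2$. The graph $W_g$ of $g$ is a maximal isotropic subspace of the split quadratic space $(U\oplus U,\,Q\oplus-Q)$. We have
$$W_g\cap(N\oplus N)=\{(v,gv)\mid v\in N\cap g^{-1}N\}.$$
For the Euclidean structure $Q\oplus Q$, this lattice has covolume $2^{r/2}H(g)\,\mathrm{covol}(N)$.

Up to a constant, our sum is therefore bounded by
$$\sum_W\mathrm{covol}\bigl(W\cap(N\oplus N)\bigr)^{-s},$$
where $W$ runs over all rational maximal isotropic subspaces. This is a sum of two Eisenstein series on the split group $\mathrm{SO}_{2r}$, one for each family of subspaces. The stabilizer of $W$ has modulus character $|\det_W|^{r-1}$. So both series converge for $s>r-1$ by Godement's criterion; see [20], II.1.5. $\square$

**2.2.** *Proposition. — Let $F\in\mathcal S_r$, and let $N$ be a marked lattice of rank $r$. For $u>r/2$ the series*
$$D_F(N,u)=\sum_{N'\subset N}b_F(N')\,[N:N']^{-u}$$
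*converges absolutely.*

*Proof.* For an isomorphism class $\mathfrak n$ of marked lattices of rank $r$, let $\nu(\mathfrak n)$ be the number of sublattices of $N$ in this class. They all have index $\iota(\mathfrak n)=(\det\mathfrak n/\det N)^{1/2}$.

Choose $\epsilon>0$ such that $s=2u-\epsilon>r$. By Cauchy–Schwarz,
$$\Bigl(\sum_{\mathfrak n}\nu(\mathfrak n)\,|b_F(\mathfrak n)|\,\iota(\mathfrak n)^{-u}\Bigr)^2\le\Bigl(\sum_{\mathfrak n}|b_F(\mathfrak n)|^2\iota(\mathfrak n)^{-\epsilon}\Bigr)\Bigl(\sum_{\mathfrak n}\nu(\mathfrak n)^2\iota(\mathfrak n)^{-s}\Bigr).$$
The first factor on the right is finite by Lemma 1.5.

The second factor is the sum of $[N:N_1]^{-s}$ over all pairs $(N_1,N_2)$ of isomorphic sublattices of $N$. For such a pair there is a $g\in \mathrm O(N\otimes\mathbb Q)$ with $N_2=gN_1$, and then $N_1\subset N\cap g^{-1}N$. So the second factor is at most
$$\sum_g\ \sum_{N_1\subset N\cap g^{-1}N}[N:N_1]^{-s}=\zeta(s)\zeta(s-1)\cdots\zeta(s-r+1)\sum_gH(g)^{-s}.$$
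This is finite because $s>r$, by Lemma 2.1. $\square$

**2.3.** *Proposition. — Let $F\in\mathcal S_r$ and fix $u>r/2$. If $D_F(N,u)=0$ for every marked lattice $N$ of rank $r$, then $F=0$.*

*Proof.* For a finite set $\Sigma$ of primes, let $D^\Sigma(N)$ be the part of the series $D_F(N,u)$ in which $[N:N']$ is prime to $\Sigma$. We claim that for $p\notin\Sigma$,
$$D^{\Sigma\cup\{p\}}(N)=\sum_{i=0}^r(-1)^i\,p^{\binom i2-iu}\sum_{\substack{pN\subset N_1\subset N\\ [N:N_1]=p^i}}D^\Sigma(N_1).\tag{2.3.1}$$

The right hand side is a finite sum of absolutely convergent series. Consider a sublattice $N'$ of index prime to $\Sigma$, and let $\rho$ be the $\mathbb F_p$-dimension of $N/(N'+pN)$. The term $b_F(N')[N:N']^{-u}$ occurs on the right with coefficient
$$\sum_{i=0}^\rho(-1)^i\,p^{\binom i2}\binom{\rho}{i}_{\!p}=\prod_{i=0}^{\rho-1}(1-p^i).$$
This is $1$ if $\rho=0$ and $0$ otherwise, which proves (2.3.1).

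By induction, $D^\Sigma(N)=0$ for all $\Sigma$ and $N$. Now let $\Sigma$ exhaust the set of primes. By Proposition 2.2, $D^\Sigma(N)$ tends to $b_F(N)$. Hence all Fourier coefficients of $F$ vanish. $\square$

## 3. Preliminaries on special cycles

**3.1.** We follow [11], Section 2. Let $G=\mathrm{GSpin}(V)$, and let $\mathcal D$ be the space of oriented negative planes in $V_{\mathbb R}$. Let $K$ be the intersection of $G(\mathbb A_f)$ with the unit group of the Clifford algebra of $L\otimes\hat{\mathbb Z}$. It preserves $L\otimes\hat{\mathbb Z}$ and acts trivially on $A$.

The modular variety of $L$ is the smooth Deligne–Mumford stack
$$X=X_L=G(\mathbb Q)\backslash\mathcal D\times G(\mathbb A_f)/K.$$
We denote by $\lambda$ the first Chern class of the line bundle of modular forms of weight one.

If $(\mathrm H_1)$ holds, the spinor norm maps $K$ onto $\hat{\mathbb Z}^*$. By strong approximation, $X$ is then connected and
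$$G(\mathbb A_f)=K\cdot G(\mathbb Q).\tag{3.1.1}$$

**3.2.** For $T\ge0$ and $\mu\in A^r$, Kudla's cycle $Z(T,\mu)\to X$ parametrizes points $(z,h)$ of $X$ together with a tuple $x\in V^r\cap h\cdot(\mu+L^r\otimes\hat{\mathbb Z})$ such that $Q(x)=T$ and $x\perp z$. One puts
$$C(T,\mu)=(-\lambda)^{r-\mathrm{rk}\,T}\,[Z(T,\mu)]\in \mathrm{CH}^r(X),\qquad \Theta_L=\sum_{T,\mu}C(T,\mu)\,q^T\mathfrak e_\mu .$$
We have $C(T\oplus0,(\mu,0))=-\lambda\,C(T,\mu)$.

The modularity theorem says that for every $\mathbb Q$-linear map $\ell\colon \mathrm{CH}^r(X)\to\mathbb C$, the series $\ell(\Theta_L)$ is a holomorphic modular form as in 1.1. See [7], or [11], Theorem A.

The entries of $x$ span a positive definite space, so $Tv=0$ implies $xv=0$. Hence $\ell(\Theta_L)$ lies in $\mathcal M_r$, and we obtain an injective map
$$\mathrm{Hom}_{\mathbb Q}\bigl(\mathrm{SC}^r(X),\mathbb C\bigr)\hookrightarrow\mathcal M_r.\tag{3.2.1}$$

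The product of two classes $C(T,\mu)$ is a sum of such classes; see [24], or [11], Theorem D. So $\mathrm{SC}^*(X)$ is a subalgebra of $\mathrm{CH}^*(X)$.

**3.3.** Let $U\subset V$ be a positive definite subspace of dimension $t<n$. Put $L'=L\cap U^\perp$ and $L''=L\cap U$. There is a finite unramified morphism
$$i_U\colon Y_U=X_{L'}\to X,$$
and $i_U^*\lambda=\lambda$. Let $\theta_{L''}$ be the vector valued theta series of genus $r$ of $L''$, which is modular of weight $t/2$.

Define a linear map
$$\mathrm{pr}\colon\mathbb C[(L'^\vee/L')^r]\otimes\mathbb C[(L''^\vee/L'')^r]\to\mathbb C[A^r]$$
by sending $\mathfrak e_{\mu'}\otimes\mathfrak e_{\mu''}$ to $\mathfrak e_{\mu'+\mu''}$ if $\mu'+\mu''$ lies in $(L^\vee)^r$, and to $0$ otherwise. This map intertwines the Weil representations. The pull-back formula of [24] and [15] reads
$$i_U^*\Theta_L=\mathrm{pr}\bigl(\Theta_{L'}\otimes\theta_{L''}\bigr).\tag{3.3.1}$$

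**3.4.** Assume $n\ge3$. The class $\lambda$ extends to an ample rational class on the Baily–Borel compactification $X^*$, whose boundary has dimension at most $1$. Hence $H^4_c(X,\mathbb Q)\cong H^4(X^*,\mathbb Q)$, and $\lambda^2$ determines a compactly supported class $\lambda^2_c$. For $r\le n-2$ we define
$$\deg\colon H^{2r}(X,\mathbb Q)\to\mathbb Q,\qquad \deg(z)=\int_Xz\,\lambda^{n-2-r}\lambda^2_c .$$
We use the same notation for classes in the Chow group.

Clearly $\deg(\lambda z)=\deg(z)$ whenever both sides are defined. The degree of a subvariety is the degree of its closure in $X^*$, counted in the orbifold sense, so it is positive. For a special subvariety it equals the volume for the invariant Chern form of $\lambda$; see [21].

For $n>2r$ we have $k>r+1$, and the Eisenstein series
$$E_L=\sum_{\gamma\in\Gamma_{r,\infty}\backslash\Gamma_r}\mathfrak e_0\big|_k\gamma$$
converges absolutely. Here the slash operator includes the Weil representation. Siegel's formula for the volumes of special cycles (see [14], §4) then reads
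$$\deg(\Theta_L)=(-1)^r\deg(X)\cdot E_L .\tag{3.4.1}$$
It does not require $X$ to be connected.

**3.5.** *Lemma. — Assume $1\le r\le n$ and $(\mathrm H_r)$. Then every marked lattice of rank $r$ is isomorphic to $N_U$ for some positive definite subspace $U\subset V$.*

*Proof.* Let the marked lattice be given by $(T,\mu)$. For a prime $p$, write $L\otimes\mathbb Z_p$ as the orthogonal sum of a lattice $L_1$ and $r$ hyperbolic planes with standard bases $e_i,f_i$. Choose $y_i\in L_1^\vee$ representing the $p$-part of $\mu_i$, and put
$$x_{p,i}=e_i+y_i+\bigl(T_{ii}-Q(y_i)\bigr)f_i+\sum_{j>i}\bigl(2T_{ij}-(y_i,y_j)\bigr)f_j .$$
The coefficients of the $f_j$ lie in $\mathbb Z_p$. The tuple $x_p$ lies in the coset $\mu$ and satisfies $Q(x_p)=T$. Its $e$-coordinates form the identity matrix, so it is a basis of a direct summand of $L^\vee\otimes\mathbb Z_p$.

As $r\le n$, the matrix $T$ is also represented by $V_{\mathbb R}$. By Hasse–Minkowski there is an $x^0\in V^r$ with $Q(x^0)=T$.

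For almost all $p$, the tuple $x^0$ already has the three properties just listed. For these primes we put $h_p=1$. For each remaining prime, Witt's theorem gives an $h_p\in \mathrm{SO}(V\otimes\mathbb Q_p)$ with $h_px^0=x_p$. We lift it to $G(\mathbb Q_p)$.

By (3.1.1) we can write $(h_p)_p=\kappa\gamma$ with $\kappa\in K$ and $\gamma\in G(\mathbb Q)$. The three properties are preserved by $K$. So the rational tuple $x=\gamma x^0$ has them at every prime, and we take $U$ to be its span. $\square$

## 4. Duality and the Lefschetz decomposition

Throughout this section we assume $r\ge1$, $3r<n$ and $(\mathrm H_r)$. These assumptions pass to smaller positive values of $r$.

**4.1.** Let $U\subset V$ be positive definite of dimension $t\le r$; we allow $U=0$. Then $Y_U$ has dimension
$$n-t\ge 2r+1\ge r+2.$$
So 3.4, including (3.4.1), applies to $Y_U$ in codimension $r$. Define
$$\ell_U\colon H^{2r}(X,\mathbb Q)\to\mathbb Q,\qquad \ell_U(z)=(-1)^r\,\frac{\deg(i_U^*z)}{\deg(Y_U)},$$
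and put $F_U^{(r)}=\ell_U(\Theta_L)\in\mathcal M_r$. With $F_0^{(0)}=1$, the definitions give
$$\Phi F_U^{(r)}=F_U^{(r-1)}\qquad\text{if }t<r.\tag{4.1.1}$$

**4.2.** *Lemma. — We have*
$$F_U^{(r)}=\sum_{\gamma\in\Gamma_{r,\infty}\backslash\Gamma_r}\vartheta_U\big|_k\gamma,\qquad\text{where}\quad \vartheta_U=\sum_{x\in N_U^r}q^{Q(x)}\,\mathfrak e_{x+L^r}.$$
*The sum $\sum_\gamma\|\vartheta_U|_k\gamma\|$ is bounded on Siegel's fundamental domain. In particular, $F_U^{(r)}$ depends only on the isomorphism class of the marked lattice $N_U$.*

*Proof.* By (3.3.1) and (3.4.1) we have $F_U^{(r)}=\mathrm{pr}(E_{L'}\otimes\theta_{L''})$. Here $E_{L'}$ has weight $k'=k-t/2>r+1$.

By the definition of $\mathrm{pr}$ we have $\mathrm{pr}(\mathfrak e_0\otimes\theta_{L''})=\vartheta_U$. Since $\theta_{L''}$ is modular and $\mathrm{pr}$ is equivariant,
$$\mathrm{pr}\bigl((\mathfrak e_0|_{k'}\gamma)\otimes\theta_{L''}\bigr)=\vartheta_U\big|_k\gamma.$$
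Summing over $\gamma$ gives the formula. The boundedness follows because $\theta_{L''}$ and $\sum_\gamma|\det(c\tau+d)|^{-k'}$ are both bounded on the fundamental domain. $\square$

**4.3.** *Proposition. — Let $F\in\mathcal S_r$.*

(i) *If $\dim U<r$, then $\langle F,F_U^{(r)}\rangle=0$.*

(ii) *If $\dim U=r$, then*
$$\langle F,F_U^{(r)}\rangle=c\,(\det N_U)^{\frac{r+1-k}2}\,D_F\bigl(N_U,\tfrac n2-r\bigr),$$
*where $c>0$ depends only on $n$ and $r$.*

*Proof.* By Lemma 4.2 we may unfold the Petersson product to an integral over $\Gamma_{r,\infty}\backslash\mathbb H_r$. Integrating first over $\xi$, we obtain a positive constant times
$$\int_{\mathrm{GL}_r(\mathbb Z)\backslash\{y>0\}}\ \sum_{x\in N_U^r}a_F\bigl(Q(x),x+L^r\bigr)\,e^{-4\pi\,\mathrm{tr}(Q(x)y)}\det(y)^{k-r-1}\,dy .$$
As $F$ is cuspidal, only linearly independent tuples $x$ contribute. This proves (i).

If $\dim U=r$, then $\mathrm{GL}_r(\mathbb Z)$ acts freely on these tuples, and its orbits correspond to the finite index sublattices $N'\subset N_U$. Unfolding once more and using (1.4.1), we get
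$$c\sum_{N'\subset N_U}a_F(N')\,(\det N')^{\frac{r+1}2-k}.$$
Since $\det N'=[N_U:N']^2\det N_U$ and $k-r-1=\frac n2-r$, this is the stated expression.

The last unfolding is justified by Proposition 2.2, because the inequality $\frac n2-r>\frac r2$ is exactly our assumption $3r<n$. $\square$

**4.4.** *Theorem. — The forms $F_U^{(r)}$ with $\dim U\le r$ span $\mathcal M_r$. The sequence*
$$0\to\mathcal S_r\to\mathcal M_r\xrightarrow{\ \Phi\ }\mathcal M_{r-1}\to0$$
*is exact.*

*Proof.* We argue by induction on $r$, starting from the fact that $F_0^{(0)}$ spans $\mathcal M_0$.

Let $W\subset\mathcal M_r$ be the span of the forms $F_U^{(r)}$ with $\dim U<r$. By (4.1.1) and the induction hypothesis, $\Phi(W)=\mathcal M_{r-1}$. This gives the exact sequence, and it shows that $\mathcal M_r=W+\mathcal S_r$. By Proposition 4.3(i), $W$ is orthogonal to $\mathcal S_r$. So the sum is direct.

It remains to show that the projections to $\mathcal S_r$ of the forms $F_U^{(r)}$ with $\dim U=r$ span $\mathcal S_r$. Let $F\in\mathcal S_r$ be orthogonal to all these projections, and hence to the forms themselves.

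By Proposition 4.3(ii) and Lemma 3.5 we have $D_F(N,\frac n2-r)=0$ for every marked lattice $N$ of rank $r$. Proposition 2.3 now gives $F=0$. $\square$

**4.5.** *Corollary. — The map (3.2.1) is an isomorphism, and $\dim \mathrm{SC}^r(X)=\sum_{t=0}^r\dim\mathcal S_t$. If $z\in \mathrm{SC}^r(X)$ and $\lambda^ez$ is homologically trivial for some $0\le e\le n-2-2r$, then $z=0$.*

*Proof.* The image of (3.2.1) contains all the forms $F_U^{(r)}$, so the first two assertions follow from Theorem 4.4. It also follows that the functionals $\ell_U$ span $\mathrm{Hom}_{\mathbb Q}(\mathrm{SC}^r(X),\mathbb C)$.

Let $z$ be as in the last assertion. For $\dim U\le r$ we have $r+e\le\dim Y_U-2$. Hence $\deg(i_U^*z)=\deg\bigl(i_U^*(\lambda^ez)\bigr)=0$. So $\ell_U(z)=0$ for all $U$, and $z=0$. $\square$

**4.6.** Kudla and Millson [17] constructed a theta series $\theta_{\mathrm{KM}}(\tau)$ for the dual pair $\mathrm{Mp}_{2r}\times \mathrm O(V)$ with values in closed $2r$-forms on $X$. For every closed compactly supported form $\eta$ of complementary degree it satisfies
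$$\int_X\theta_{\mathrm{KM}}(\tau)\wedge\eta=\ell_\eta(\Theta_L)(\tau),$$
where $\ell_\eta$ denotes the pairing with $\eta$. By Poincaré duality, every linear form on $H^{2r}(X,\mathbb C)$ is of the form $\ell_\eta$.

The Kudla–Millson lift of $F\in\mathcal S_r$ is the closed form $\Lambda(F)=\langle\theta_{\mathrm{KM}},F\rangle$. It is antilinear in $F$, and
$$\int_X\Lambda(F)\wedge\eta=\langle\ell_\eta(\Theta_L),F\rangle.\tag{4.6.1}$$
Up to this point the assumptions of this section play no role.

By Theorem 4.4 we can choose $\eta$ such that $\ell_\eta(\Theta_L)=F$. So $\Lambda(F)$ is not exact unless $F=0$. Together with Corollary 4.5, this proves Theorem 1.

**4.7.** Let $N$ be a marked lattice of rank $t\le r$, given by $(T,\mu)$. Let $Z^{\mathrm{pr}}(N)$ be the union of those components of $Z(T,\mu)$ on which $x$ spans a primitive sublattice of the dual lattice.

Sorting the tuples $x$ by the saturation of their span, we find
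$$[Z(T,\mu)]=\sum_{N_1\supset N}[Z^{\mathrm{pr}}(N_1)].\tag{4.7.1}$$
The sum runs over the finitely many overlattices of $N$ equipped with a marking that extends $\mu$. By induction on $\det N$ it follows that $[Z^{\mathrm{pr}}(N)]\in \mathrm{SC}^t(X)$.

By [11], Section 2.3, and (3.1.1), the stack $Z^{\mathrm{pr}}(N)$ is a disjoint union of stacks $Y_U$ with $N_U\cong N$.

**4.8.** We now prove Theorem 2. The pairing is defined because $2r\le n-2$.

Suppose that $z\in \mathrm{SC}^r(X)$ is orthogonal to $\mathrm{SC}^r(X)$, and let $U$ be positive definite of dimension $t\le r$. By Lemma 4.2, the number $\ell_{U'}(z)$ is the same for all $U'$ with $N_{U'}\cong N_U$. The projection formula and 4.7 therefore give
$$0=\deg\bigl(z\,\lambda^{r-t}[Z^{\mathrm{pr}}(N_U)]\bigr)=(-1)^r\deg\bigl(Z^{\mathrm{pr}}(N_U)\bigr)\,\ell_U(z).$$
Hence $\ell_U(z)=0$ for all $U$, and $z=0$. So the pairing is non-degenerate.

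For $1\le t\le r$, multiplication by $\lambda$ is an isometric embedding $\mathrm{SC}^{t-1}(X)\to \mathrm{SC}^t(X)$ of non-degenerate spaces. Let $P^t$ be the orthogonal complement of its image, and let $P^0=\mathbb Q$. This gives the orthogonal decomposition.

A functional vanishes on $\lambda\,\mathrm{SC}^{t-1}(X)$ if and only if its generating series is killed by $\Phi$. Hence $\mathrm{Hom}_{\mathbb Q}(P^t,\mathbb C)\cong\mathcal S_t$. The last assertion of Theorem 2 is contained in Corollary 4.5. $\square$

## 5. Examples beyond the range

In this section we prove Theorem 3. Let $L$ be even unimodular, with
$$n=24j+2,\qquad r=8j+2,\qquad k=12j+2\qquad(j\ge1).$$
The modular forms are now scalar valued of level one.

**5.1.** Put $\kappa=8j+1$, and let $f$ be a normalized cuspidal eigenform of weight $2\kappa\ge18$ for $\mathrm{SL}_2(\mathbb Z)$. As $\kappa$ is odd, the functional equation gives $L(\kappa,f)=0$.

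We have $\kappa\equiv r/2\pmod2$. By Ikeda's theorem [12] there is a non-zero cuspidal eigenform $F$ of genus $r$ and weight $\kappa+r/2=k$ whose standard $L$-function is
$$L(s,F)=\zeta(s)\prod_{i=1}^rL\bigl(s+\kappa+\tfrac r2-i,\,f\bigr).$$
This function vanishes at all integers $s$ with $2\le s\le r/2=4j+1$.

Let $\pi$ be an irreducible constituent of the automorphic representation of $\mathrm{Sp}_{2r}$ generated by $F$ or by $\bar F$. Since $k>r$, its archimedean component is in the discrete series. So the archimedean $L$-factor has no pole for $\mathrm{Re}(s)>0$, and the complete $L$-function $L(s,\pi)$ vanishes at the same integers.

**5.2.** We use the following part of the non-vanishing criterion of Gan, Qiu and Takeda, stated in the introduction of [10].

Let $V_0,V_1,\dots$ be a Witt tower of even dimensional quadratic spaces with trivial discriminant character. Suppose that $V_i$ has Witt index $i\le 2r$ and dimension $m$, with $2r+1<m\le4r+2$. If the theta lift of $\pi$ to $\mathrm O(V_i)$ is non-zero and the lifts to the earlier members of the tower vanish, then $L(\frac m2-r,\pi)\ne0$.

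In our case $V=V_2$, and $V_0$ is positive definite of dimension $24j$. The dimensions $m=24j$, $24j+2$, $24j+4$ all lie in the stated range. The corresponding points $\frac m2-r$ are $4j-2$, $4j-1$ and $4j$.

By 5.1, $L(s,\pi)$ vanishes at all three points. Applying the criterion successively to $V_0$, $V_1$ and $V_2$, we find that the theta lift of $\pi$ to $\mathrm O(V)$ is zero. In particular, $\Lambda(F)=0$.

**5.3.** By (4.6.1), the form $F$ is orthogonal to $\ell(\Theta_L)$ for every linear form $\ell$ on $H^{2r}(X,\mathbb C)$. So $F$ is not itself such a series.

This means that the linear map $(c_T)\mapsto\sum c_T\,a_F(T)$, defined on finitely supported rational sequences, does not factor through the cohomology class of $\sum c_T\,C(T)$. This proves Theorem 3. $\square$

**5.4.** *Example.* — The first case is the lattice of signature $(26,2)$. Theorem 1 applies in codimension at most $8$. In codimension $10$, the Ikeda lift of the cusp form of weight $18$ lies in the kernel of the Kudla–Millson lift.

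## 6. Application: The moduli space of K3 surfaces

**6.1.** Let $h$ be a primitive vector of square $2g-2$ in the K3 lattice $\Lambda_{K3}$, and let $L$ be $h^\perp$ with the sign of the form reversed. Then
$$L\cong \mathrm{II}_{18,2}\oplus\langle2g-2\rangle .$$
So $n=19$, and the hypotheses of Theorem 1 hold for $r\le6$.

We identify $\mathcal F_g$ with $\widetilde{\mathrm O}(L)\backslash\mathcal D$, where $\widetilde{\mathrm O}(L)$ is the stabilizer of $h$ in $\mathrm O(\Lambda_{K3})$. It is a quotient of the coarse space of $X=X_L$ by a finite group. Its Chow ring and its rational cohomology therefore embed compatibly in those of $X$.

Let $\Lambda\subset\Lambda_{K3}$ be a primitive sublattice of signature $(1,t)$ that contains $h$. It determines the Noether–Lefschetz locus $\mathcal F_\Lambda$ of codimension $t$, which is the image of the periods orthogonal to $\Lambda$.

**6.2.** *Lemma. — For $r\le6$ we have $\mathrm{NL}^r(\mathcal F_g)=\mathrm{SC}^r(X)$.*

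A general comparison of this kind is given by Li and Ye in [19]. We include the short argument for the case we need.

*Proof.* Write $\Lambda\otimes\mathbb Q=\mathbb Qh\oplus U$. Orthogonal projection maps $\Lambda_{K3}$ onto $L^\vee$ with kernel $\mathbb Zh$, and $\Lambda$ is the inverse image of $N_U$. Hence the marked lattice $N_U$ determines the pair $(\Lambda,h)$ up to isometry.

Let $t\le6$. By Nikulin [22], Theorem 1.14.4, every isometry between two such primitive sublattices extends to $\Lambda_{K3}$. So the subspaces $U'$ with $N_{U'}\cong N_U$ form a single $\widetilde{\mathrm O}(L)$-orbit.

By [22], Corollary 1.13.5, the lattice $\Lambda^\perp$ splits a hyperbolic plane. Acting by $-1$ on this plane exchanges the two components of the period domain of $\Lambda^\perp$, so $\mathcal F_\Lambda$ is irreducible.

It follows that $[Z^{\mathrm{pr}}(N_U)]$ is a positive multiple of the pull-back of $[\mathcal F_\Lambda]$. As $\mathrm{SC}^*(X)$ is a ring, 4.7 gives $\mathrm{NL}^r(\mathcal F_g)\subset \mathrm{SC}^r(X)$.

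The other inclusion follows from (4.7.1) once we know that $\lambda\in \mathrm{NL}^1(\mathcal F_g)$. If this failed, some functional on $\mathrm{SC}^1(X)$ would have a non-zero constant generating series. That is impossible in weight $21/2$. $\square$

Theorem 4 follows from Lemma 6.2 and Theorem 1.

**6.3.** *Remark.* — Bergeron, Li, Millson and Moeglin [2] proved that $H^{2r}(\mathcal F_g,\mathbb Q)$ is spanned by Noether–Lefschetz classes for $r\le4$. Combined with Theorem 4, this gives
$$\mathrm{NL}^r(\mathcal F_g)\xrightarrow{\ \sim\ }H^{2r}(\mathcal F_g,\mathbb Q),\qquad b_{2r}(\mathcal F_g)=\sum_{t=0}^r\dim\mathcal S_t\qquad(r\le4).$$
For $r=1$ this is the known formula for the Picard number of $\mathcal F_g$; see [5], [18] and [2].

## References

[1] A. Andrianov, V. Kalinin, *On the analytic properties of standard zeta functions of Siegel modular forms.* Math. USSR Sb. 35 (1979).

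[2] N. Bergeron, Z. Li, J. Millson, C. Moeglin, *The Noether–Lefschetz conjecture and generalizations.* Invent. Math. 208 (2017).

[3] S. Böcherer, *Über die Fourier-Jacobi-Entwicklung Siegelscher Eisensteinreihen.* Math. Z. 183 (1983).

[4] R. Borcherds, *The Gross–Kohnen–Zagier theorem in higher dimensions.* Duke Math. J. 97 (1999).

[5] J. Bruinier, *Borcherds products on $\mathrm O(2,l)$ and Chern classes of Heegner divisors.* Lecture Notes in Math. 1780, Springer, 2002.

[6] J. Bruinier, J. Funke, *On the injectivity of the Kudla–Millson lift and surjectivity of the Borcherds lift.* Moonshine: the first quarter century and beyond. Cambridge Univ. Press, 2010.

[7] J. Bruinier, M. Westerholt-Raum, *Kudla's modularity conjecture and formal Fourier–Jacobi series.* Forum Math. Pi 3 (2015). Correction: arXiv:2510.05031.

[8] J. Bruinier, R. Zuffetti, *The Lefschetz decomposition of the Kudla–Millson theta function.* Preprint, 2024.

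[9] W. Duke, R. Howe, J.-S. Li, *Estimating Hecke eigenvalues of Siegel modular forms.* Duke Math. J. 67 (1992).

[10] W. T. Gan, Y. Qiu, S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula.* Invent. Math. 198 (2014).

[11] B. Howard, K. Madapusi, *Kudla's modularity conjecture on integral models of orthogonal Shimura varieties.* arXiv:2211.05108.

[12] T. Ikeda, *On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$.* Ann. of Math. 154 (2001).

[13] P. Kiefer, R. Zuffetti, *The injectivity of the Kudla–Millson lift in genus two.* Preprint, 2023.

[14] S. Kudla, *Special cycles and derivatives of Eisenstein series.* Heegner points and Rankin $L$-series. MSRI Publ. 49, Cambridge Univ. Press, 2004.

[15] S. Kudla, *Remarks on generating series for special cycles on orthogonal Shimura varieties.* Algebra Number Theory 15 (2021).

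[16] S. Kudla, *On the subring of special cycles.* arXiv:2001.09068.

[17] S. Kudla, J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables.* Publ. Math. IHÉS 71 (1990).

[18] D. Maulik, R. Pandharipande, *Gromov–Witten theory and Noether–Lefschetz theory.* A celebration of algebraic geometry. Clay Math. Proc. 18, 2013.

[19] Z. Li, Z. Ye, *Special cycles and Picard groups of Baily–Borel compactifications.* arXiv:2610.38187.

[20] C. Moeglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series.* Cambridge Tracts in Math. 113, 1995.

[21] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case.* Invent. Math. 42 (1977).

[22] V. Nikulin, *Integral symmetric bilinear forms and some of their applications.* Math. USSR Izv. 14 (1980).

[23] R. Pandharipande, Q. Yin, *Relations in the tautological ring of the moduli space of K3 surfaces.* J. Eur. Math. Soc. 22 (2020).

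[24] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Kohnen–Zagier theorem over totally real fields.* Compos. Math. 145 (2009).

[25] W. Zhang, *Modularity of generating functions of special cycles on Shimura varieties.* Thesis, Columbia University, 2009.
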